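\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\title{Solutions of the vector Allen--Cahn system with interfaces concentrating near a nondegenerate minimal partition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
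\maketitle

\noindent{\bf Abstract.}
The energy of the Allen--Cahn system $-\ep\Delta u+\ep^{-1}\nabla W(u)=0$ with a multi-well potential Gamma-converges to a weighted area of partitions. Isolated local minimizers of this area are therefore limits of solutions. For unstable stationary partitions the corresponding statement has been open, even for three segments meeting at a point of a planar domain.

We prove it on compact Riemannian manifolds of every dimension, for nondegenerate partitions whose minimal sheets meet in triple and quadruple junctions. The solutions exist for all small $\ep$, and their Morse index equals that of the partition. We assume no symmetry, and nothing about the uniqueness or nondegeneracy of transition profiles.

\section{Introduction}

We look for solutions with a prescribed pattern of interfaces of the system
\begin{equation}\label{AC}
-\ep\Delta u+\frac1\ep\nabla W(u)=0\quad\text{in }M,\qquad\text{with Neumann conditions on }\partial M.
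\end{equation}
Here $u:M\to\R^m$, and $(M,g)$ is a compact connected Riemannian manifold of dimension $n\ge2$ with smooth, possibly empty, boundary. The associated energy is
\[
E_\ep(u):=\int_M e_\ep(u),\qquad e_\ep(u):=\frac\ep2|\nabla u|^2+\frac1\ep W(u).
\]
The potential $W\in C^2(\R^m;[0,\infty))$ is assumed to satisfy, for some $R_0>\max_i|p_i|$,
\begin{equation}\label{W1}
W^{-1}(0)=\{p_1,\dots,p_N\},\qquad p\cdot\nabla W(p)\ge0\quad\text{for }|p|\ge R_0 .
\end{equation}
Baldo \cite{Baldo} showed that as $\ep\to0$ the energies $E_\ep$ Gamma-converge to the functional
\[
E(\Omega):=\sum_{i<j}\sigma_{ij}\,\calH^{n-1}(\partial^*\Omega_i\cap\partial^*\Omega_j)
\]
on partitions $\Omega=(\Omega_1,\dots,\Omega_N)$. The surface tension $\sigma_{ij}$ is $d_W(p_i,p_j)$, where $d_W$ is the distance defined by the length $\int\sqrt{2W(\gamma)}\,|\gamma'|$. We impose the usual stability condition on the tensions (see \cite{LM,FHLS}):
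\begin{equation}\label{W2}
\sigma_{ij}=|q_i-q_j|\quad\text{for some affinely independent }q_1,\dots,q_N\in\R^{N-1}.
\end{equation}
It is automatic for $N=2$, it is the strict triangle inequality for $N=3$, and it holds for every $N$ if the tensions are equal. Our subject is the following question.

\begin{center}
{\it Is a given stationary partition, possibly unstable,\\ the limit of solutions of \eqref{AC}?}
\end{center}

For isolated $L^1$-local minimizers of $E$ the answer is yes, by the argument of Kohn and Sternberg \cite{KS}. Sternberg and Ziemer \cite{SZ} produced stable triple junctions in certain planar domains in this way. For the scalar equation, Pacard and Ritor\'e \cite{PR} obtained nondegenerate minimal hypersurfaces by gluing. Some hypothesis of this kind is needed; see \cite{CG}.

Gluing is hard to carry over to systems, because it requires an invertibility theory for the model solutions. One-dimensional profiles need not be unique or nondegenerate. Entire triple junction solutions were first found under symmetry assumptions \cite{BGS}, and only recently without them \cite{AG,SS}. On the variational side, Flores, Padilla and Tonegawa \cite{FPT} used linking to find a higher energy solution for a triple-well potential in a planar domain, and discussed its relation to triple junctions. We know of no result that, without symmetry, identifies a prescribed unstable junction as a limit of solutions.

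A different route was opened by Colinet, Jerrard and Sternberg \cite{CJS} for Ginzburg--Landau vortex lines, building on \cite{JSt}. A nondegenerate geodesic is a saddle point of length in a weak topology: it minimizes under finitely many linear constraints, and a family of deformations with the same number of parameters shortens it. Gamma-convergence passes this geometry to the approximate energies. To keep the resulting critical points near the geodesic, \cite{CJS} uses the convergence of the gradient flow to a Brakke flow with a lower density bound, and then excludes nearby stationary varifolds. De Philippis and Pigati \cite{DP} extended this to smooth minimal submanifolds of codimension one and two in all dimensions. See \cite{Badran} for a recent realization theorem in codimension three.

For \eqref{AC} both halves of this scheme are missing. The weak saddle property is known for smooth submanifolds \cite{White,IM,DP}, and for junctions the closest result is the local minimality of flat planar networks with fixed boundary values \cite{FHLS}. Moreover, for general $W$ no analogue of the scalar monotonicity formula is available. Bethuel's compactness theory \cite{Bethuel} (see also \cite{DFWW}) is two-dimensional, and the recent convergence theorem to Brakke flow in \cite{LT} concerns particular potentials.

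We prove the first half for partitions and find a substitute for the second.

\begin{theorem}\label{thm:intro}
Assume \eqref{W1} and \eqref{W2}. Let $S=(S_1,\dots,S_N)$ be a regular stationary partition of $M$ that is nondegenerate and has Morse index $\ell$. Then for every sufficiently small $\ep>0$ there is a solution $u_\ep$ of \eqref{AC} with Morse index exactly $\ell$, such that
\[
u_\ep\to\sum_ip_i\one_{S_i}\ \text{ in }L^1,\qquad
\int_M\phi\,e_\ep(u_\ep)\to\sum_{i<j}\sigma_{ij}\int_{\partial S_i\cap\partial S_j}\phi\,d\calH^{n-1}
\]
as $\ep\to0$, for every $\phi\in C(M)$.
\end{theorem}

The terminology is explained in Section \ref{sec:2}. In brief, $S$ consists of minimal hypersurfaces that meet $\partial M$ orthogonally and meet each other in threes, at the angles given by Young's law. The triple junctions may in turn meet in fours. For $n=3$ and equal tensions these are the configurations of Plateau's laws \cite{Taylor}. Corollary \ref{cor:triod} applies the theorem to unstable triods in planar domains.

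The proof has three parts.

\begin{itemize}
\item In Section \ref{sec:3} we show that $S$ strictly minimizes $E$ among $L^1$-close partitions that satisfy $\ell$ linear constraints $P=0$. This is the analogue for partitions of White's strong minimax theorem \cite{White}. We do not use regularity theory for minimizers. Instead we combine paired calibrations \cite{LM} and the relative energy of \cite{FHLS,FHLS2} with a blow-up argument. As in Simon's work \cite{Simon}, the main point is that the height excess does not concentrate on the singular set.

\item In Section \ref{sec:4} we construct diffeomorphisms $\Phi_w$, $w\in\R^\ell$, such that $w\mapsto E_\ep(v\circ\Phi_w^{-1})$ is strictly concave for {\em every} $v$ that is close to $S$ and has nearly the same energy. The computation is that of the second inner variation in \cite{Le}. Marques and Neves \cite{MN} used a similar concavity property of varifolds.

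\item In Section \ref{sec:5} we minimize $\max_wE_\ep(v\circ\Phi_w^{-1})$ over the maps $v$ near $S$ with $P(v)=0$. The saddle geometry keeps the minimizer close to $S$, and concavity turns it into a free critical point. Reductions of this type are familiar from the generalized Nehari manifold \cite{SW}. Here the maximization runs over deformations of the domain, and it replaces the gradient flow and the analysis of limit varifolds.
\end{itemize}

We do not treat junctions that reach $\partial M$, points where five or more phases meet, or degenerate partitions.

\section{Background and notation}\label{sec:2}

\subsection{Partitions}

A {\em partition} $\Omega$ is an $N$-tuple of sets of finite perimeter that partition $M$ up to null sets. Reduced boundaries are taken in the interior of $M$. We write $\chi_i=\one_{\Omega_i}$ and $I_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$, and $\bn_{ij}$ is the outer unit normal of $\Omega_i$ on $I_{ij}$. We set
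\[
e_{ij}:=\frac{q_j-q_i}{\sigma_{ij}},\qquad p_\Omega:=\sum_i\chi_ip_i,\qquad q_\Omega:=\sum_i\chi_iq_i,\qquad \mu_\Omega:=|Dq_\Omega| .
\]
Thus $\mu_\Omega=\sigma_{ij}\calH^{n-1}$ on $I_{ij}$, and $E(\Omega)=\mu_\Omega(M)$.

Let $\Xi$ be a continuous $W^{1,1}$ field of linear maps $\R^{N-1}\to TM$ whose values along $\partial M$ are tangent to $\partial M$. Define $\dv\Xi$ by $\dv\Xi\cdot e=\dv(\Xi e)$. The Gauss--Green formula gives
\begin{equation}\label{GG}
\sum_{i<j}\int_{I_{ij}}\Xi e_{ij}\cdot\bn_{ij}\,d\mu_\Omega=-\int_M\dv\Xi\cdot q_\Omega .
\end{equation}

\subsection{Regular stationary partitions}

For $K\subset\{1,\dots,N\}$ let $\Pi_K$ be the span of the $e_{ij}$ with $i,j\in K$. We fix $\alpha\in(0,1)$, which may be as small as we like.

\begin{definition}\label{def:reg}
A partition $S$ into open sets is {\em regular and stationary} if the following holds. For each $x\in M$ there are $k\in\{0,1,2,3\}$, a set $K$ of $k+1$ indices, and coordinates $(y,z)\in\Pi_K\times\R^{n-k}$ centered at $x$, such that:
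\begin{enumerate}
\item[(S1)] In the chart, $S_i$ is empty for $i\notin K$, and for $i\in K$ it equals $\{y\cdot q_i>y\cdot q_j\text{ for all }j\in K\setminus\{i\}\}$.
\item[(S2)] Along $\{y=0\}$ the adjoint $(dy)^*:\Pi_K\to TM$ is an isometric embedding.
\item[(S3)] The chart is smooth if $k\le2$. If $k=3$ it is $C^1$ and is smooth where $y\ne0$, with $|\nabla^a(y,z)|\le C_a|y|^{1+\alpha-a}$ for $a\ge2$.
\item[(S4)] If $x\in\partial M$, then $k\le1$ and $M$ corresponds to $\{z_1\ge0\}$.
\end{enumerate}
In addition, the hypersurfaces separating two phases are minimal and meet $\partial M$ orthogonally.
\end{definition}

Condition (S3) allows the sheets to be only $C^{1,\alpha}$ at a quadruple junction.

We fix such an $S$. Let $\Sigma$, $\Gamma$ and $T$ be the sets of points with $k=1$, $2$ and $3$ respectively. Let $\Sigma_{ij}$ be the part of $\Sigma$ between $S_i$ and $S_j$, with unit normal $\nu_{ij}$ pointing into $S_j$. We abbreviate $\mu:=\mu_S$ and $L:=E(S)$. On $\Gamma$, condition (S2) expresses Young's law
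\begin{equation}\label{Young}
\sigma_{ij}\nu_{ij}+\sigma_{jl}\nu_{jl}+\sigma_{li}\nu_{li}=0 .
\end{equation}

With the convention $\dist(\cdot,\varnothing)=\infty$, define
\begin{gather*}
d_j:=\min\{1,\dist(\cdot,S_j)\},\qquad\rho:=\min\{1,\dist(\cdot,T)\},\qquad\omega:=\rho^{\alpha-2},\\
\theta_j:=\omega\min\{d_j,\rho\},\qquad f_j:=\omega\min\{d_j,\rho\}^2+d_j^2 .
\end{gather*}
Then $d_j\le\theta_j\le\rho^{\alpha-1}$. If $T$ is empty, then $\theta_j=d_j$ and $f_j=2d_j^2$. The {\em height excess} of a partition is
\[
h(\Omega)^2:=\sum_j\int_{\Omega_j}\theta_j .
\]

The local models are polyhedral, so $\min\{1,\dist(\cdot,\Sigma_{ij})\}\le C(d_i+d_j)$. Suppose that $F$ vanishes on $\Sigma_{ij}$, that $|F|\le C\rho^a$, and that $|\nabla F|\le C\rho^{a-1}$. Then
\begin{equation}\label{vanish}
|F|\le C\rho^{a-1}\min\{d_i+d_j,\rho\}.
\end{equation}
Indeed, one uses the gradient bound where $\dist(\cdot,\Sigma_{ij})\le\rho/2$ and the bound on $F$ elsewhere.

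\subsection{A calibration and the relative energy}

The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:cal}
There is a continuous field $A$ of linear maps $\R^{N-1}\to TM$, smooth off $\Gamma\cup T$ and locally $C^{1,1}$ off $T$, with the following properties. The operator norm of $A$ is at most $1$. The values of $A$ along $\partial M$ are tangent to $\partial M$. The vector field $\xi_{ij}:=Ae_{ij}$ equals $\nu_{ij}$ on $\Sigma_{ij}$. Finally,
\[
|\nabla A|\le C\rho^{\alpha-1},\qquad|\nabla^2A|\le C\omega .
\]
\end{lemma}

Given a partition $\Omega$, put $r:=1-\xi_{ij}\cdot\bn_{ij}\ge0$ on $I_{ij}$, and define the {\em relative energy} $\calR(\Omega):=\int r\,d\mu_\Omega$. On $I_{ij}$ we have
\begin{equation}\label{r}
2r=|\bn_{ij}-\xi_{ij}|^2+1-|\xi_{ij}|^2,\qquad|A^*\bn_{ij}-e_{ij}|^2\le2r .
\end{equation}
Since $\calR(S)=0$, formula \eqref{GG} yields
\begin{equation}\label{identity}
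E(\Omega)-L=\calR(\Omega)-\int_M\dv A\cdot(q_\Omega-q_S).
\end{equation}

The function $|\xi_{ij}|^2$ is maximal on $\Sigma_{ij}$, and $\Sigma_{ij}$ is minimal. Hence $\dv\xi_{ij}=0$ on $\Sigma_{ij}$. By \eqref{vanish} with $a=\alpha-1$, we have $|\dv\xi_{ij}|\le C\theta_j$ in $S_i$. Therefore
\begin{equation}\label{divbound}
|\dv A\cdot(q_\Omega-q_S)|\le C\sum_j\chi_j\theta_j .
\end{equation}

On $\Sigma_{ij}$, writing $\xi=\xi_{ij}$ and $\nu=\nu_{ij}$, define
\[
b:=\nabla_\nu\xi,\qquad c:=-\tfrac12\partial_\nu^2|\xi|^2\ge0,\qquad\kappa:=\partial_\nu\dv\xi .
\]
The field $b$ is tangent to $\Sigma$, and $|b|^2+c+|\kappa|\le C\omega$.

\subsection{Second variation and nondegeneracy}

A normal displacement $\varphi$ is a family of functions $\varphi_{ij}=-\varphi_{ji}$ on the sheets $\Sigma_{ij}$. Let $\calV$ be the space of displacements with $\varphi_{ij}\in H^1(\Sigma_{ij})$ whose traces satisfy
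\begin{equation}\label{compat}
\sigma_{ij}\varphi_{ij}+\sigma_{jl}\varphi_{jl}+\sigma_{li}\varphi_{li}=0\quad\text{on }\Gamma .
\end{equation}
Let $\calX$ be the space of smooth vector fields that are tangent to $\partial M$ and vanish near $T$. By \eqref{Young}, $X\cdot\nu\in\calV$ for every $X\in\calX$. Define
\begin{equation}\label{Q}
Q(\varphi):=\int_\Sigma\big(|\nabla\varphi+\varphi b|^2+(c+\kappa)\varphi^2\big)\,d\mu .
\end{equation}
The next lemma identifies $Q$ with the usual second variation of $E$. In particular, $Q$ does not depend on $A$.

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item[(i)] If $\Phi_t$ is the flow of $X\in\calX$, then $E(\Phi_tS)=L+\frac12t^2Q(X\cdot\nu)+o(t^2)$.
\item[(ii)] The set $\{X\cdot\nu:X\in\calX\}$ is dense in $\calV$.
\item[(iii)] The form $Q$ is bounded on $\calV$, and it has discrete spectrum, bounded below, with respect to $L^2(\mu)$.
\end{enumerate}
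\end{lemma}

\begin{proof}
(i) We apply \eqref{identity} to $\Omega=\Phi_tS$, and set $\varphi=X\cdot\nu$. For $x\in\Sigma$, at the point $\Phi_t(x)$ we have
\[
\bn-\xi=-t(\nabla\varphi+\varphi b)+o(t),\qquad1-|\xi|^2=t^2c\varphi^2+o(t^2).
\]
These quantities are uniformly $O(t)$ and $O(t^2)$ respectively, because $A$ is $C^{1,1}$ near the support of $X$. By \eqref{r} and dominated convergence,
\[
2t^{-2}\calR\to\int\big(|\nabla\varphi+\varphi b|^2+c\varphi^2\big)\,d\mu .
\]
Away from $\Gamma$, integration across the sheets shows that the last term of \eqref{identity}, with its sign, contributes $\frac12t^2\int\kappa\varphi^2d\mu+o(t^2)$. Within distance $\delta$ of $\Gamma$ the integrand is $O(t)$ by \eqref{divbound}, and it is supported on a set of volume $O(\delta t)$. Letting $\delta\to0$ gives (i).

(ii) Near $T$ each sheet is, in coordinates, the product of a planar sector with $\R^{n-3}$. The two-dimensional Hardy inequality gives
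\begin{equation}\label{Hardy}
\int_\Sigma\frac{\varphi^2}{\rho^2\log^2(2/\rho)}\,d\mu\le C\|\varphi\|_{H^1}^2 .
\end{equation}
Multiplication by a scalar function preserves \eqref{compat}. Using logarithmic cut-off functions and a partition of unity, we may therefore assume that $\varphi$ is supported in a chart with $k\le2$.

The case $k=1$ is clear. If $k=2$, identify the three sheets with one half-space. The left side of \eqref{compat} then lies in $H^1_0$, so $\varphi$ can be approximated by smooth triples that satisfy \eqref{compat}. For such a triple choose $X$ with $X\cdot\nu=\varphi$ on $\Gamma$. The remainder lies in $H_0^1$ of each sheet, and it can be approximated by smooth functions supported away from $\Gamma$.

(iii) By \eqref{Hardy}, for every $\eta>0$ we have $\int\omega\varphi^2d\mu\le\eta\|\varphi\|_{H^1}^2+C_\eta\|\varphi\|_{L^2}^2$. So $Q$ is a compact perturbation of the Dirichlet form.
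\end{proof}

We call $S$ {\em nondegenerate} if $0$ is not an eigenvalue of $Q$ on $\calV$. Its {\em Morse index} $\ell$ is the number of negative eigenvalues, counted with multiplicity. The Morse index of a solution $u$ of \eqref{AC} is the largest dimension of a subspace of $H^1(M;\R^m)$ on which $D^2E_\ep(u)$ is negative definite.

\subsection{Gamma-limit of the Allen--Cahn energy}\label{ss:gamma}

We first modify $W$ outside the ball $\{|p|\le R_0+1\}$. We replace it by $W(\varrho(|p|)p/|p|)+\beta(|p|)$, where $\varrho$ and $\beta$ are smooth and nondecreasing. On $[0,R_0+1]$ we take $\varrho(t)=t$ and $\beta=0$, and for large $t$ we take $\varrho$ constant and $\beta$ quadratic.

The new potential satisfies \eqref{W1}, has a bounded Hessian, and grows quadratically. The tensions are unchanged, since projection onto $\{|p|\le R_0\}$ increases neither length nor $W$. We work with the new potential, for which $E_\ep$ is of class $C^2$ on $H^1$, until the last step of Section \ref{sec:5}.

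We need the following form of Baldo's theorem. The Appendix recalls the proof.

\begin{theorem}[\cite{Baldo}]\label{thm:gamma}
\begin{enumerate}
\item[(i)] If $E_\ep(v_\ep)\le C$, then along a subsequence $v_\ep\to p_\Omega$ in $L^1$ for some partition $\Omega$. Every weak limit of the measures $e_\ep(v_\ep)\vol_g$ along this subsequence dominates $\mu_\Omega$. This holds for every smooth metric on $M$.
\item[(ii)] There are $v_\ep\in H^1(M;\R^m)$ such that
\begin{equation}\label{prepared}
v_\ep\to p_S\ \text{ in }L^1,\qquad\limsup_{\ep\to0}E_\ep(v_\ep)\le L .
\end{equation}
\end{enumerate}
\end{theorem}

\section{A strong minimax property of stationary partitions}\label{sec:3}

Let $F_1,\dots,F_\ell:M\to\R^m$ be smooth and vanish near $\Gamma\cup T$. Define the displacements $\bar F_a$ and the constraint map $P$ by
\[
\bar F_a:=\frac{F_a\cdot(p_j-p_i)}{\sigma_{ij}}\ \text{ on }\Sigma_{ij},\qquad
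P(v):=\Big(\int_MF_a\cdot(v-p_S)\Big)_{a=1}^\ell .
\]

\begin{proposition}\label{prop:minimax}
Suppose that $Q(\varphi)>0$ for every nonzero $\varphi\in\calV$ such that $\int\bar F_a\varphi\,d\mu=0$ for all $a$. Then there is $\delta_0>0$ such that $E(\Omega)>L$ for every partition $\Omega$ with
\[
0<\|p_\Omega-p_S\|_{L^1}\le\delta_0,\qquad P(p_\Omega)=0 .
\]
\end{proposition}

The competitors are arbitrary partitions of finite perimeter. They may have any topology, and any phase may appear anywhere. The idea is to show that a sequence of counterexamples, magnified by the factor $1/h$ in the normal direction, converges to a nonzero element of $\calV$ with $Q\le0$.

\begin{proof}
Steps 1 and 2 apply to every partition $\Omega$. We write $h=h(\Omega)$ and $\calR=\calR(\Omega)$.

\medskip\noindent{\em Step 1:} Put $D:=(r+f_i+f_j)^{1/2}$ on $I_{ij}$. We claim that
\begin{equation}\label{D}
\int D^2\,d\mu_\Omega\le C(\calR+h^2).
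\end{equation}
Fix $j$. By \eqref{W2} there is $c_j\in\R^{N-1}$ with $c_j\cdot e_{jl}=1$ for all $l\ne j$. By \eqref{r}, on $I_{jl}$ we have
\[
Ac_j\cdot\bn_{jl}\ge1-|c_j|\sqrt{2r}\ge\tfrac12-Cr .
\]
The function $f_j$ is bounded and continuous, and $|\nabla f_j|+f_j|\nabla A|\le C\theta_j$. Hence
\[
\frac12\int_{\partial^*\Omega_j}f_j\,d\calH^{n-1}\le\int_{\Omega_j}\dv(f_jAc_j)+C\calR\le C(h^2+\calR).
\]
Summing over $j$ proves \eqref{D}.

\medskip\noindent{\em Step 2:} We show that for every $\eta>0$ there is a neighborhood $U$ of $\Gamma\cup T$, independent of $\Omega$, such that
\begin{equation}\label{nonconc}
\sum_j\int_{\Omega_j\cap U}\theta_j\le\eta\,(\calR+h^2).
\end{equation}
Consider a chart with $k\in\{2,3\}$. Let $\psi\ge0$ be a smooth cut-off function that is supported close to the center and equals $1$ near it. It suffices to prove that
\begin{equation}\label{gain}
\int_{\Omega_j}\psi\,\theta_j\,|y|^{-\alpha/2}\le C(\calR+h^2)
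\end{equation}
for every $j$, with $C$ depending on the chart. Indeed, $\Gamma\cup T$ is compact, so we can first choose the part of $U$ near $T$ and then the part near the rest of $\Gamma$.

Put $\beta=\alpha/2$, and let $\dv_0$ be the Euclidean divergence in the chart. For the compactly supported fields $Y$ below, $\int_{\Omega_j}\dv_0Y$ in coordinates equals the integral of $Y\cdot\bn$ over $\partial^*\Omega_j$ against a bounded positive density.

Suppose first that $j\notin K$. Then $\theta_j$ and $f_j$ are bounded below on the support of $\psi$. The field $Y=\psi|y|^{\beta-1}y$ is bounded, and $\dv_0Y\ge\psi|y|^{\beta-1}-C$. By \eqref{D},
\[
\int_{\Omega_j}\psi|y|^{\beta-1}\le C(\calR+h^2).
\]
Since $\theta_j\le C|y|^{\alpha-1}$, this gives \eqref{gain}.

Now let $j\in K$. We use the linear coordinates $y_l:=-y\cdot e_{jl}$, $l\in K\setminus\{j\}$, on $\Pi_K$. In these coordinates $S_j=\{y_l>0\text{ for all }l\}$. Define
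\[
s:=\max_l\,(-y_l)_+,\qquad Z:=\sum_l(y_l+s)\,\partial_{y_l},\qquad G:=(s+|Z|)^{\beta+1-k},
\]
and $Y:=\psi\,sG\,Z$. Here $|Z|$ is the Euclidean norm of the coefficients, all of which are nonnegative. The quantities $s$ and $d_j$ are comparable, and so are $s+|Z|$ and $|y|$.

Almost everywhere on $\{s>0\}$, the derivatives along $Z$ satisfy $Zs=0$ and $Z|Z|=|Z|$, and $\dv_0Z=k-1$. Therefore
\[
\dv_0(sGZ)=sG\Big(k-1+(\beta+1-k)\frac{|Z|}{s+|Z|}\Big)\ge\beta\,sG .
\]
If $k=2$, then $\theta_j\simeq s$ and $f_j\simeq s^2$. If $k=3$, then $\theta_j\simeq s|y|^{\alpha-2}$ and $f_j\simeq s^2|y|^{\alpha-2}$. In both cases
\begin{equation}\label{Ybounds}
\theta_j|y|^{-\alpha/2}\le C\,sG,\qquad sG|Z|\le C\min\{\theta_j,f_j^{1/2}\}.
\end{equation}

We next claim that
\begin{equation}\label{flux}
Y\cdot\bn_{jl}\le C|Y|D\quad\text{on }I_{jl}.
\end{equation}
If $l\notin K$, this holds because $f_l$ is bounded below. If $l\in K$, let $\hat\nu:=-\nabla y_l/|\nabla y_l|$. Then $Y\cdot\hat\nu\le0$, and $\hat\nu=\xi_{jl}$ on $\Sigma_{jl}$. Both $\hat\nu$ and $\xi_{jl}$ have gradients of size $O(\rho^{\alpha-1})$, and when $k=3$ they agree on $T$. So they differ by $O(\rho^\alpha)$, and \eqref{vanish} gives
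\[
|\xi_{jl}-\hat\nu|\le C\rho^{\alpha-1}\min\{d_j+d_l,\rho\}\le C(f_j+f_l)^{1/2}.
\]
Together with \eqref{r}, this shows that $|\bn_{jl}-\hat\nu|\le CD$, and \eqref{flux} follows.

The field $Y$ is continuous and belongs to $W^{1,1}$. By \eqref{Ybounds}, \eqref{flux} and \eqref{D},
\[
\int_{\Omega_j}\psi\,sG\le C\int D^2\,d\mu_\Omega+C\int_{\Omega_j}\theta_j\le C(\calR+h^2).
\]
This proves \eqref{gain}, and hence \eqref{nonconc}.

\medskip\noindent{\em Step 3:} Suppose that the proposition is false. Then there is a sequence of partitions $\Omega\ne S$ such that
\[
p_\Omega\to p_S\text{ in }L^1,\qquad P(p_\Omega)=0,\qquad E(\Omega)\le L .
\]
We omit the index of the sequence and pass to subsequences freely. We have $h>0$ and $h\to0$. Lower semicontinuity and $E(\Omega)\le L$ give $\mu_\Omega\rightharpoonup\mu$. By \eqref{identity}, \eqref{divbound} and \eqref{D},
\begin{equation}\label{Rh}
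\calR+\int D^2\,d\mu_\Omega\le Ch^2 .
\end{equation}

Let $V$ be a Lipschitz domain whose closure is disjoint from $\overline{S_l}$. Then $\theta_l$ and $f_l$ are bounded below on $V$, so the volume and the perimeter of $\Omega_l$ in $V$ are $O(h^2)$. The relative isoperimetric inequality improves the first bound:
\begin{equation}\label{absent}
\calH^{n-1}(\partial^*\Omega_l\cap V)\le Ch^2,\qquad|\Omega_l\cap V|=o(h^2).
\end{equation}

\medskip\noindent{\em Step 4:} We now identify the limit near a sheet $\Sigma_{ij}$. Write $\xi=\xi_{ij}$. Let $B$ be a small coordinate ball in $\Sigma_{ij}$, or a half-ball at $\partial M$, with coordinates $z$. The flow of $\xi$ gives coordinates $(z,s)$ on a {\em box} $V=B\times(-\delta,\delta)$ in which $\partial_s=\xi$. We take $V$ so small that its closure meets $\overline{S_l}$ only for $l=i,j$. In $V$ we have $S_j=\{s>0\}$ and $d_i+d_j=|s|+O(s^2)$.

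Let $I:=\partial^*\Omega_j\cap V$, with {\em inner} normal $\bn$. By \eqref{absent}, $I$ differs from $I_{ij}\cap V$ by a set of measure $O(h^2)$. So \eqref{r} and \eqref{Rh} give
\begin{equation}\label{tilt}
\int_I\big(|\bn-\xi|^2+s^2\big)\,d\calH^{n-1}\le Ch^2,\qquad\calH^{n-1}(I)\le C .
\end{equation}
Since $\xi\cdot\partial_{z_a}=O(s)$, we have $|\bn\cdot\partial_{z_a}|\le C(|\bn-\xi|+|s|)$. Also, $\bn\cdot\xi<0$ implies $|\bn-\xi|\ge1$. Consequently the rescaled function $\hat\chi(z,t):=\chi_j(z,ht)$, defined for $|t|<\delta/h$, satisfies
\begin{equation}\label{resc}
\int(1+|t|)\,d|D_z\hat\chi|+\int d|D_t\hat\chi|+\int|t|\,|\hat\chi-\one_{t>0}|\le C,\qquad\int d(D_t\hat\chi)^-\le Ch^2 .
\end{equation}
The bound on the third term comes from the definition of $h$.

By compactness in $BV$, $\hat\chi$ converges in $L^1_{\rm loc}$ to a characteristic function that is nondecreasing in $t$. The limit is therefore $\one_{t>\varphi(z)}$ for some $\varphi=\varphi_{ij}\in L^2(B)$.

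No height is lost at $|t|=\infty$. To see this, let $Z_t:=\{z:\hat\chi(z,t)\ne\one_{t>0}\}$. If $t$ and $t'$ have the same sign and $|t|>|t'|$, then almost everywhere $|Z_t|\le|Z_{t'}|+Ch^2$, by the last bound in \eqref{resc}. Averaging over $\tau/2<|t'|<\tau$ gives
\[
|Z_t|\le C(\tau^{-2}+h^2)\quad\text{for almost every }|t|>\tau .
\]
For large $\tau$ the relative isoperimetric inequality in $B$ gives
\[
|Z_t|\le C|Z_t|^{1/(n-1)}\operatorname{Per}(Z_t;B).
\]
This is also true when $n=2$. Hence
\[
\int_{|t|>\tau}|t|\,|Z_t|\,dt\le C(\tau^{-2}+h^2)^{\frac1{n-1}}\int|t|\,d|D_z\hat\chi|\le C(\tau^{-2}+h^2)^{\frac1{n-1}} .
\]
It follows that $\int(1+|t|)\,|\hat\chi-\one_{t>\varphi}|\to0$. Thus for every $\psi\in C(\overline V)$,
\begin{align}
\frac1h\int_V\psi\,(\chi_j-\one_{S_j})&\to-\int_B\psi\,\varphi\,d\calH^{n-1},\label{first}\\
\frac1{h^2}\int_V\psi\,|s|\,|\chi_j-\one_{S_j}|&\to\frac12\int_B\psi\,\varphi^2\,d\calH^{n-1}.\label{second}
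\end{align}
By \eqref{first}, $\varphi$ does not depend on the box. A diagonal argument defines $\varphi$ on all of $\Sigma$.

\medskip\noindent{\em Step 5:} We show that in each box $\varphi\in H^1(B)$, and that
\begin{equation}\label{lsc}
\liminf\frac2{h^2}\int_{I_{ij}\cap V}r\,d\calH^{n-1}\ge\int_B\big(|\nabla\varphi+\varphi b|^2+c\varphi^2\big)\,d\calH^{n-1}.
\end{equation}
By \eqref{tilt}, $\int_I|1-\bn\cdot\xi|\to0$. Moreover $D_t\hat\chi\rightharpoonup D_t\one_{t>\varphi}$. Therefore
\begin{equation}\label{graph}
\int_I\psi(z,s/h)\,d\calH^{n-1}\to\int_B\psi(z,\varphi(z))\,d\calH^{n-1}
\end{equation}
for every continuous $\psi$ with compact support in the interior of $B\times\R$. Since $\int_I(s/h)^2\le C$, this remains true when $\psi$ grows at most linearly in its last variable. We have $1-|\xi|^2=cs^2+O(s^3)$ and $1-|\xi|^2\ge0$. Cutting off in $s/h$ and applying \eqref{graph}, we obtain
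\begin{equation}\label{cterm}
\liminf h^{-2}\int_{I_{ij}\cap V}(1-|\xi|^2)\ge\int_Bc\varphi^2 .
\end{equation}

Next let $Y=\zeta(s)\sum_aY^a(z)\partial_{z_a}$ be smooth and compactly supported in the interior of $V$, with $\zeta=1$ near $0$. Near $B$ the field $Y$ commutes with $\xi$. Hence on $B$
\[
\xi\cdot\nabla_\xi Y=\xi\cdot\nabla_Y\xi=0 .
\]
It follows that $\dv Y=\dv_\Sigma Y$ on $B$, and that $Y\cdot\xi=s\,Y\cdot b+O(s^2)$. By \eqref{first} and \eqref{graph},
\begin{align*}
\frac1h\int_IY\cdot(\bn-\xi)&=-\frac1h\int_V(\chi_j-\one_{S_j})\dv Y-\frac1h\int_IY\cdot\xi\\
&\to\int_B\varphi\,(\dv_\Sigma Y-Y\cdot b).
\end{align*}
The limit is the same if $I$ is replaced by $I_{ij}\cap V$. Since $|\bn-\xi|^2\ge2hY\cdot(\bn-\xi)-h^2|Y|^2$, we find
\[
\liminf\frac1{h^2}\int_{I_{ij}\cap V}|\bn-\xi|^2\ge\int_B\big(2\varphi\,(\dv_\Sigma Y-Y\cdot b)-|Y|^2\big).
\]
The left side is finite. Taking the supremum over $Y$ shows that $\varphi\in H^1(B)$, and turns the right side into $\int_B|\nabla\varphi+\varphi b|^2$. With \eqref{cterm} and \eqref{r}, this proves \eqref{lsc}.

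\medskip\noindent{\em Step 6:} We put the local limits together. In a box, apart from the phases controlled by \eqref{absent}, we have
\begin{align*}
\sum_l\chi_l\theta_l&=\big(\omega+O(s)\big)\,|s|\,|\chi_j-\one_{S_j}|,\\
-\dv A\cdot(q_\Omega-q_S)&=\sigma_{ij}\big(\kappa+O(s)\big)\,|s|\,|\chi_j-\one_{S_j}| .
\end{align*}
By \eqref{absent}, regions away from $\overline\Sigma$ contribute $o(h^2)$ to the integrals of both functions. By \eqref{nonconc}, \eqref{divbound} and \eqref{Rh}, the neighborhood $U$ of $\Gamma\cup T$ contributes at most $C\eta h^2$. We use a partition of unity and \eqref{second}, and then let $\eta\to0$. This gives
\begin{equation}\label{norm}
\frac12\int_\Sigma\omega\varphi^2\,d\calH^{n-1}=1,\qquad
-\frac1{h^2}\int_M\dv A\cdot(q_\Omega-q_S)\to\frac12\int_\Sigma\kappa\varphi^2\,d\mu .
\end{equation}
In particular $\varphi\ne0$.

Summing \eqref{lsc} over disjoint boxes that exhaust almost all of $\Sigma$, we get
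\[
\liminf\frac{2\calR}{h^2}\ge\int_\Sigma\big(|\nabla\varphi+\varphi b|^2+c\varphi^2\big)\,d\mu .
\]
Because $|b|^2\le C\omega$, it follows that $\varphi_{ij}\in H^1(\Sigma_{ij})$. By \eqref{identity} and \eqref{norm},
\begin{equation}\label{Qneg}
Q(\varphi)\le\liminf2h^{-2}\big(E(\Omega)-L\big)\le0 .
\end{equation}
Finally, \eqref{first}, \eqref{absent} and $P(p_\Omega)=0$ give $\int\bar F_a\varphi\,d\mu=0$ for every $a$.

\medskip\noindent{\em Step 7:} It remains to verify \eqref{compat}. We work in a chart with $k=2$ and $K=\{i,j,l\}$.

Within distance $\delta$ of $\Gamma$, and for $t\le\delta$, the set $\{q_\Omega\ne q_S\}$ has volume at most $C\delta t+Ch^2/t$. The first term bounds the volume of the part within distance $t$ of $\Sigma$, and the second bounds the rest by the definition of $h$. With $t=h\delta^{-1/2}$ the bound becomes $Ch\sqrt\delta$. So \eqref{first} and \eqref{absent} imply that
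\begin{equation}\label{firstglobal}
\frac1h\int\Psi\cdot(q_\Omega-q_S)\to-\sum\int_{\Sigma_{ij}}(\Psi\cdot e_{ij})\,\varphi_{ij}\,d\mu
\end{equation}
for every continuous $\Psi$ supported in the chart. Here and below the sum runs over the three pairs $ij$, $jl$, $li$.

Let $J$ be the skew-symmetric map of $\R^{N-1}$ that rotates the plane $\Pi_K$ by a right angle and vanishes on $\Pi_K^\perp$. We apply \eqref{GG} with $\Xi=\zeta AJ$, where $\zeta$ is smooth and supported in the chart. On any interface, with the corresponding $e$ and $\bn$, we have by \eqref{r}
\[
|AJe\cdot\bn|=|Je\cdot(A^*\bn-e)|\le\sqrt{2r}.
\]
For the partition $S$ this quantity vanishes. Hence
\[
\Big|\int\dv\Xi\cdot(q_\Omega-q_S)\Big|\le C\,\calR^{1/2}\,\|\zeta\|_{L^2(\mu_\Omega)} .
\]
We divide by $h$ and use \eqref{firstglobal}. With $t_{ij}:=AJe_{ij}$, the result is
\begin{equation}\label{rot}
\Big|\sum\int_{\Sigma_{ij}}\varphi_{ij}\,\dv(\zeta t_{ij})\,d\mu\Big|\le C\|\zeta\|_{L^2(\mu)} .
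\end{equation}

The field $t_{ij}$ is tangent to $\Sigma_{ij}$, so that $\dv(\zeta t_{ij})=\dv_\Sigma(\zeta t_{ij})+O(|\zeta|)$ there. On $\Gamma$ the map $A$ is an isometry from $\Pi_K$ onto the normal plane of $\Gamma$. Therefore $t_{ij},t_{jl},t_{li}$ are the unit conormals of the three sheets, and they are either all inward or all outward. We integrate by parts on each sheet, using $\varphi\in H^1$. Then \eqref{rot} becomes
\[
\Big|\int_\Gamma\zeta\sum\sigma_{ij}\varphi_{ij}\,d\calH^{n-2}\Big|\le C\|\zeta\|_{L^2(\mu)} .
\]
The right side can be made arbitrarily small without changing $\zeta$ on $\Gamma$. This proves \eqref{compat}.

Thus $\varphi$ is a nonzero element of $\calV$ that is orthogonal to every $\bar F_a$ and satisfies \eqref{Qneg}. This contradicts the hypothesis.
\end{proof}

\section{Finding good deformations}\label{sec:4}

From now on $S$ is nondegenerate with index $\ell$. Given $X_1,\dots,X_\ell\in\calX$ and $w\in\R^\ell$, let $\Phi_w$ be the time-one flow of $X_w:=\sum_aw_aX_a$. Let $|\cdot|_w$ be the norm on covectors defined by the metric $\Phi_w^*g$, and let $J_w$ be the Jacobian of $\Phi_w$. A change of variables gives
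\begin{equation}\label{calE}
\calE_\ep(w,v):=E_\ep(v\circ\Phi_w^{-1})=\int_M\Big(\frac\ep2|dv|_w^2+\frac1\ep W(v)\Big)J_w .
\end{equation}
In particular $\calE_\ep$ is smooth in $w$ for every $v\in H^1$.

\begin{proposition}\label{prop:deform}
One can choose $F_1,\dots,F_\ell$, fields $X_1,\dots,X_\ell\in\calX$, a closed ball $\mathbb B\subset\R^\ell$ centered at $0$, and a smooth function $\calE_0$ on $\mathbb B$, so that the following hold.
\begin{enumerate}
\item[(i)] The $F_a$ satisfy the hypothesis of Proposition \ref{prop:minimax}.
\item[(ii)] The matrix with entries $\mathsf N_{ab}:=\int_Mp_S\cdot\dv(F_a\otimes X_b)$ is invertible.
\item[(iii)] We have $\calE_0(0)=L$ and $\nabla\calE_0(0)=0$, and $D^2\calE_0$ is negative definite on $\mathbb B$.
\item[(iv)] If $v_\ep$ satisfies \eqref{prepared}, then $\calE_\ep(\cdot,v_\ep)\to\calE_0$ in $C^2(\mathbb B)$.
\end{enumerate}
\end{proposition}

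Note that $v_\ep$ in (iv) is not assumed to solve any equation.

\subsection{The limit of the energy tensor}

The following lemma is a version of the Reshetnyak-type result in \cite{LuMo}. We identify $\nu$ with a covector.

\begin{lemma}\label{lem:tensor}
If $v_\ep$ satisfies \eqref{prepared}, then, weakly as measures,
\[
\ep\sum_{i=1}^mdv_\ep^i\otimes dv_\ep^i\,\vol_g\rightharpoonup\nu\otimes\nu\,\mu,\qquad\frac1\ep W(v_\ep)\vol_g\rightharpoonup\frac12\mu .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ and $\lambda$ be subsequential limits of the two families. By Theorem \ref{thm:gamma}(i), $\frac12\operatorname{tr}\Theta+\lambda\ge\mu$. The left side has mass at most $L$, so equality holds.

Let $\mathsf k$ be a smooth symmetric bilinear form on covectors. For small $t$ define a metric $g_t$ by $g_t^{-1}=g^{-1}+t\mathsf k$, and let $j_t=\vol_{g_t}/\vol_g$. Theorem \ref{thm:gamma}(i), applied to the metric $g_t$, gives
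\[
\int j_t\,d\mu+\frac t2\int j_t\,\mathsf k:d\Theta\ \ge\ \int j_t\big(1+t\,\mathsf k(\nu,\nu)\big)^{1/2}d\mu .
\]
There is equality at $t=0$, so the derivatives at $t=0$ agree. Thus $\Theta=\nu\otimes\nu\,\mu$, and then $\lambda=\frac12\mu$.
\end{proof}

\subsection{Choosing the constraints and the vector fields}

\begin{proof}[Proof of Proposition \ref{prop:deform}]
Let $\varphi_1,\dots,\varphi_\ell$ be $L^2(\mu)$-orthonormal eigenfunctions of $Q$ with negative eigenvalues. By nondegeneracy, $Q$ has a positive lower bound on the unit sphere of their orthogonal complement.

Choose smooth displacements $\bar F_a$, compactly supported in $\Sigma$ and $L^2$-close to $\varphi_a$. Choose smooth $F_a$ that vanish near $\Gamma\cup T$ and induce these displacements. If $\varphi$ is orthogonal to every $\bar F_a$, then its projection onto the span of the $\varphi_a$ is small compared with $\|\varphi\|_{L^2}$. This gives (i).

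By Lemma \ref{lem:Q}(ii) we can choose $X_a\in\calX$ with $X_a\cdot\nu$ close to $\varphi_a$ in $H^1$. Then $Q(X_w\cdot\nu)\le-c_0|w|^2$ for some $c_0>0$. Integration by parts shows that
\[
\mathsf N_{ab}=-\int\bar F_a\,X_b\cdot\nu\,d\mu .
\]
This matrix is close to minus the identity, which gives (ii).

We now change the $X_a$ without changing their values on $\Sigma$. Let $\psi:\Sigma\to[0,1]$ be smooth and compactly supported, and equal to $1$ outside a small neighborhood of $\Gamma\cup T$. Over the support of $\psi$ we use the coordinates $(z,s)$ given by the flow of $\xi_{ij}$, and replace $X_a$ by
\[
X_a-\zeta(s)\,s\,\psi(z)\,(\nu\cdot\nabla_\nu X_a)(z)\,\xi_{ij},
\]
where $\zeta$ is a cut-off function equal to $1$ near $0$. The new field belongs to $\calX$, and $\nu\cdot\nabla_\nu X_a$ has been multiplied by $1-\psi$. For a suitable $\psi$ we therefore have
\begin{equation}\label{stretch}
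\int(\nu\cdot\nabla_\nu X_w)^2\,d\mu\le\frac{c_0}2|w|^2 .
\end{equation}

Define
\[
\calE_0(w):=\frac12\int\big(|\nu|_w^2+1\big)J_w\,d\mu .
\]
The coefficients in \eqref{calE} are smooth in $(w,x)$, so Lemma \ref{lem:tensor} gives (iv) on any ball. Since $E(\Phi_wS)=\int|\nu|_wJ_w\,d\mu$, we have
\[
\calE_0(w)=E(\Phi_wS)+\frac12\int\big(|\nu|_w-1\big)^2J_w\,d\mu .
\]
Here $|\nu|_w-1=-\nu\cdot\nabla_\nu X_w+O(|w|^2)$. By Lemma \ref{lem:Q}(i) and \eqref{stretch}, we get $\calE_0(0)=L$, $\nabla\calE_0(0)=0$, and
\[
D^2\calE_0(0)[w,w]=Q(X_w\cdot\nu)+\int(\nu\cdot\nabla_\nu X_w)^2d\mu\le-\frac{c_0}2|w|^2 .
\]
So (iii) holds if $\mathbb B$ is small.
\end{proof}

\section{Proof of the main result}\label{sec:5}

Fix the objects given by Proposition \ref{prop:deform}, and let $\delta_0$ be as in Proposition \ref{prop:minimax}. Define
\begin{gather*}
\mathcal C:=\big\{v\in H^1(M;\R^m):\ P(v)=0,\ \|v-p_S\|_{L^1}\le\delta_0\big\},\\
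\mathcal G_\ep(v):=\max_{w\in\mathbb B}\calE_\ep(w,v).
\end{gather*}
Theorem \ref{thm:intro} is contained in the following more precise statement.

\begin{theorem}\label{thm:main}
For all small $\ep>0$ the functional $\mathcal G_\ep$ has a minimizer $v_\ep$ in $\mathcal C$, and $\calE_\ep(\cdot,v_\ep)$ has a unique maximum point $w_\ep$ in $\mathbb B$. The map
\[
u_\ep:=v_\ep\circ\Phi_{w_\ep}^{-1}
\]
is a classical solution of \eqref{AC} with $|u_\ep|\le R_0$, and its Morse index is $\ell$. As $\ep\to0$ we have $w_\ep\to0$, $u_\ep\to p_S$ in $L^1$, and $e_\ep(u_\ep)\vol_g\rightharpoonup\mu$.
\end{theorem}

\begin{proof}
{\em Step 1:} We first show that minimizers exist and that
\begin{equation}\label{upper}
\limsup_{\ep\to0}\ \min_{\mathcal C}\mathcal G_\ep\le L .
\end{equation}
Let $\tilde v_\ep$ be given by Theorem \ref{thm:gamma}(ii). Changing variables, we see that the maps $w\mapsto P(\tilde v_\ep\circ\Phi_w^{-1})$ converge in $C^1(\mathbb B)$ to $w\mapsto P(p_S\circ\Phi_w^{-1})$. The limit vanishes at $0$, where its derivative is the invertible matrix $\mathsf N$. So there are $\tilde w_\ep\to0$ with $P(\tilde v_\ep\circ\Phi_{\tilde w_\ep}^{-1})=0$.

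The maps $\tilde v_\ep\circ\Phi_{\tilde w_\ep}^{-1}$ still satisfy \eqref{prepared}, and they lie in $\mathcal C$ for small $\ep$. By Proposition \ref{prop:deform}(iii) and (iv), the values of $\mathcal G_\ep$ at these maps tend to $\max_{\mathbb B}\calE_0=L$.

The set $\mathcal C$ is weakly closed. The functional $\mathcal G_\ep\ge E_\ep$ is coercive, and it is weakly lower semicontinuous as a supremum of such functionals. Hence a minimizer $v_\ep$ exists, and \eqref{upper} holds.

\medskip\noindent{\em Step 2:} We show that the minimizers converge to $p_S$. By \eqref{upper}, $\limsup E_\ep(v_\ep)\le L$. By Theorem \ref{thm:gamma}(i), every sequence $\ep\to0$ has a subsequence along which $v_\ep\to p_\Omega$ in $L^1$, where
\[
E(\Omega)\le L,\qquad P(p_\Omega)=0,\qquad\|p_\Omega-p_S\|_{L^1}\le\delta_0 .
\]
Proposition \ref{prop:minimax} forces $\Omega=S$. So the whole family $v_\ep$ satisfies \eqref{prepared}. In particular, the $L^1$ constraint is inactive for small $\ep$.

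By Proposition \ref{prop:deform}, for small $\ep$ the function $\calE_\ep(\cdot,v_\ep)$ has negative definite Hessian on $\mathbb B$. It therefore has a unique maximum point $w_\ep$, and $w_\ep\to0$. It follows that $u_\ep$ satisfies \eqref{prepared} too. The convergence of the energy measures is then given by Lemma \ref{lem:tensor}.

\medskip\noindent{\em Step 3:} We prove that $u_\ep$ is a critical point. Put $P_0(\eta):=(\int F_a\cdot\eta)_a$, and let $\eta$ be smooth with $P_0(\eta)=0$. Then $v_\ep+t\eta\in\mathcal C$ for small $t$.

The function $f(t,w):=\calE_\ep(w,v_\ep+t\eta)$ is $C^2$. For small $t$ it is strictly concave in $w$, and by the implicit function theorem its maximum point $w(t)$ is a $C^1$ function of $t$ with $w(0)=w_\ep$. The function
\[
\mathsf m(t):=f(t,w(t))=\mathcal G_\ep(v_\ep+t\eta)
\]
satisfies $\mathsf m'(t)=\partial_tf(t,w(t))$, and it has a minimum at $t=0$. Hence $\partial_tf(0,w_\ep)=0$. By linear algebra and density, there is $\lambda\in\R^\ell$ such that
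\begin{equation}\label{EL}
D_v\calE_\ep(w_\ep,v_\ep)[\eta]=\lambda\cdot P_0(\eta)\quad\text{for all }\eta\in H^1 .
\end{equation}
This is a Neumann problem for the smooth metric $\Phi_{w_\ep}^*g$, so $v_\ep\in H^2$.

Consequently $w\mapsto v_\ep\circ\Phi_w^{-1}$ is a $C^1$ map into $H^1$. Its partial derivatives at $w_\ep$ are $\zeta_b\circ\Phi_{w_\ep}^{-1}$, where
\[
\zeta_b:=-dv_\ep(Z_b),\qquad Z_b:=(d\Phi_w)^{-1}\partial_{w_b}\Phi_w\big|_{w=w_\ep}.
\]
The fields $Z_b$ are tangent to $\partial M$, and they converge to $X_b$ in $C^1$. Therefore
\begin{equation}\label{matrix}
\int F_a\cdot\zeta_b=\int v_\ep\cdot\dv(F_a\otimes Z_b)\to\mathsf N_{ab}.
\end{equation}
Since $w_\ep$ is an interior maximum point, \eqref{EL} gives
\[
0=\partial_{w_b}\calE_\ep(w_\ep,v_\ep)=\lambda\cdot P_0(\zeta_b)\qquad(b=1,\dots,\ell).
\]
By \eqref{matrix}, $\lambda=0$ for small $\ep$. Thus $v_\ep$ is a critical point of $\calE_\ep(w_\ep,\cdot)$, and $u_\ep$ is a critical point of $E_\ep$.

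\medskip\noindent{\em Step 4:} We compute the index. The form $\mathcal Q:=D_v^2\calE_\ep(w_\ep,v_\ep)$ is the pull-back of $D^2E_\ep(u_\ep)$ under composition with $\Phi_{w_\ep}^{-1}$, so it has the same index. Let $\mathcal Z$ be the span of the $\zeta_b$. By \eqref{matrix}, $\dim\mathcal Z=\ell$ and $H^1=\ker P_0\oplus\mathcal Z$.

Because $u_\ep$ is a critical point, the Hessian of $f$ at $(0,w_\ep)$ is the quadratic form
\[
(t,w)\mapsto\mathcal Q\Big(t\eta+\sum_bw_b\zeta_b\Big).
\]
Taking $t=0$, we see that $\mathcal Q$ is negative definite on $\mathcal Z$. So the index is at least $\ell$. Moreover,
\[
\max_{\zeta\in\mathcal Z}\mathcal Q(\eta+\zeta)=\mathsf m''(0)\ge0
\]
for smooth $\eta\in\ker P_0$. The left side is continuous in $\eta$ and is unchanged if an element of $\mathcal Z$ is added to $\eta$. It is therefore nonnegative for all $\eta\in H^1$. If $\eta$ is $\mathcal Q$-orthogonal to $\mathcal Z$, it equals $\mathcal Q(\eta)$. Hence $\mathcal Q\ge0$ on a subspace of codimension $\ell$, and the index is exactly $\ell$.

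\medskip\noindent{\em Step 5:} Finally we return to the original potential. Test the equation with $(|u_\ep|-R_0)_+\,u_\ep/|u_\ep|$. By \eqref{W1}, the function $(|u_\ep|-R_0)_+$ has zero gradient. It is therefore constant, and the constant is zero for small $\ep$ because $u_\ep\to p_S$.

So $|u_\ep|\le R_0$, and the modification made in Section \ref{ss:gamma} affects neither the equation nor the second variation. By elliptic regularity $u_\ep$ is a classical solution.
\end{proof}

We close with the simplest unstable junction. The quantity $\Delta$ below is of the kind that appears in the stability criterion of Ikota and Yanagida \cite{IY}.

\begin{corollary}\label{cor:triod}
Let $N=3$, assume \eqref{W1} and the strict triangle inequalities, and let $M\subset\R^2$ be a smooth bounded domain. Let $S$ be a regular stationary partition formed by three segments with a common endpoint, of lengths $L_l$ and tensions $\sigma_l$. Suppose that they end on $\partial M$ at points where the curvature $H_l$ is positive, and that
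\[
\Delta:=\sum_{l=1}^3\sigma_l\Big(\frac1{H_l}-L_l\Big)\ne0 .
\]
Then $p_S$ is the $L^1$ limit of solutions $u_\ep$ of \eqref{AC}. Their Morse index is $2$ if $\Delta>0$ and $3$ if $\Delta<0$.
\end{corollary}

\begin{proof}
The second variation is
\[
Q(\varphi)=\sum_l\sigma_l\Big(\int_0^{L_l}(\varphi_l')^2-H_l\,\varphi_l(L_l)^2\Big),\qquad\sum_l\sigma_l\varphi_l(0)=0 .
\]
It is positive definite on the subspace where every $\varphi_l(L_l)$ vanishes. Minimizing with the values $x_l=\varphi_l(L_l)$ fixed reduces $Q$ to the form
\[
\frac{(\sum_l\sigma_lx_l)^2}{\sum_l\sigma_lL_l}-\sum_l\sigma_lH_lx_l^2
\]
on $\R^3$, which has the same index and nullity. This form is negative definite on the plane $\sum\sigma_lx_l=0$. The maximum of $(\sum\sigma_lx_l)^2/\sum\sigma_lH_lx_l^2$ is $\sum\sigma_l/H_l$, so the remaining eigenvalue has the sign of $\Delta$. Now apply Theorem \ref{thm:intro}.
\end{proof}

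\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:cal}}

The pointwise conditions on $A$ are convex. By a partition of unity it suffices to construct $A$ near the center of each chart.

If $k=0$, take $A=0$. If $k=1$, take $A=\xi\otimes e_{ij}$, where $\xi$ is a smooth unit field that extends $\nu_{ij}$ and is tangent to $\partial M$. Such a field exists because $\Sigma$ meets $\partial M$ orthogonally.

If $k\ge2$, define
\[
O:=(dy)^*\big(dy\,(dy)^*\big)^{-1/2}.
\]
This is an isometric embedding of $\Pi_K$ in $TM$, and we extend it by zero on $\Pi_K^\perp$. We shall correct it by rotations of $TM$.

\medskip\noindent{\bf Triple junctions.} Label the three sheets cyclically by $l=1,2,3$, with data $\sigma_l$, $e_l$, $\nu_l$ and inward conormals $\tau_l$. On $\Gamma$ we have $\sum\sigma_l\nu_l=\sum\sigma_l\tau_l=0$, and $\tau_l=J\nu_l$, where $J$ is a rotation by a right angle of the normal plane of $\Gamma$. For later use, we let $O$ be any smooth field that is isometric on a fixed subspace containing the $e_l$, vanishes on its orthogonal complement, and makes the errors $\nu_l-Oe_l$ small. We make three corrections.

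First, on $\Gamma$ the triples $(Oe_l)$ and $(\nu_l)$ have the same Gram matrix. There is a rotation that carries the first to the second, depends smoothly on both, and is the identity when they agree. We extend this rotation off $\Gamma$ and apply it to $O$. The errors now vanish on $\Gamma$.

Second, at a point of $\Gamma$ put $b_l:=\nabla_{\tau_l}(\nu_l-Oe_l)$, which is orthogonal to $\nu_l$. We look for a linear map $B$ from the normal plane to the skew-symmetric endomorphisms of $TM$ such that $B(\tau_l)\nu_l=b_l$ for $l=1,2,3$. The components tangent to $\Gamma$ can always be matched, because a quadratic form on a plane can be prescribed in three pairwise non-parallel directions. The components along $\tau_l$ require a linear form $\vartheta$ with $\vartheta(\tau_l)=b_l\cdot\tau_l$. Such a form exists if and only if
\begin{equation}\label{solv}
\sum_l\sigma_l\,b_l\cdot\tau_l=0 .
\end{equation}

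To check \eqref{solv}, note that minimality gives $\tau_l\cdot\nabla_{\tau_l}\nu_l=-\dv_\Gamma\nu_l$. The weighted sum of these terms vanishes by Young's law. On the other hand, $\tau_l\cdot\nabla_X(Oe_l)$ is the connection form of the orthonormal frame induced by $O$ on the plane spanned by the $e_l$. It is linear in $X$ and independent of $l$. Evaluating it at $X=\tau_l$ and summing with weights $\sigma_l$ gives zero. This proves \eqref{solv}.

We replace $O$ by $\exp(\tilde B)O$, where $\tilde B$ is smooth and skew-symmetric, vanishes on $\Gamma$, and has normal derivative $B$ there. The errors now vanish to second order on $\Gamma$.

Third, on the $l$-th sheet let $B_l$ be the logarithm of the plane rotation that carries $Oe_l$ to $\nu_l$. It is smooth up to $\Gamma$ and vanishes to second order there. Extend it smoothly to a sector around the sheet, keeping this property. Let $\psi_l$ be cut-off functions that depend only on the angle around $\Gamma$ in the chart, have disjoint supports, and equal $1$ near the respective sheets. Then
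\[
A:=\exp\Big(\sum_l\psi_lB_l\Big)O
\]
is $C^{1,1}$ and is smooth off $\Gamma$. It has norm $1$, and $Ae_l=\nu_l$ on each sheet.

Each correction is estimated linearly by finitely many derivatives of the errors. Thus, if the geometry and $O$ are bounded in $C^6$ and the initial errors are at most $\delta$ in $C^6$, then $A$ differs from the initial $O$ by $O(\delta)$ in $C^{1,1}$. Near a single sheet the same holds, using only the plane rotation.

\medskip\noindent{\bf Quadruple junctions.} By (S2) and (S3), we have $|\nabla^aO|\le C\rho^{\alpha-a}$ for $a\ge1$. Likewise $|\nabla^a(\nu_{ij}-Oe_{ij})|\le C\rho^{\alpha-a}$ on $\Sigma_{ij}$ for $a\ge0$.

Cover a small neighborhood of the center, minus $T$, by balls $V$ with bounded overlap, whose radii are comparable to $\rho$ and smaller than $\rho/2$. We can arrange that each ball is centered on $\Gamma$ and meets only the three adjacent sheets, or else meets at most one sheet and not $\Gamma$. Let $\psi_V$ be a subordinate partition of unity with $|\nabla^a\psi_V|\le C\rho^{-a}$.

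After rescaling $V$ to unit size, the geometry is uniformly bounded and the errors are $O(\rho^\alpha)$. The previous construction therefore gives a field $A_V$ with the required pointwise properties and with
\[
|\nabla^a(A_V-O)|\le C\rho^{\alpha-a}\qquad(a=0,1,2).
\]
Set $A:=\sum\psi_VA_V=O+\sum\psi_V(A_V-O)$ off $T$, and $A:=O$ on $T$. This field has all the stated properties. \qed

\subsection{On the proof of Theorem \ref{thm:gamma}}

(i) Let $\phi_i:=\min\{d_W(p_i,\cdot),\max_j\sigma_{ij}\}$. Then
\[
|\nabla(\phi_i\circ v_\ep)|\le\sqrt{2W(v_\ep)}\,|\nabla v_\ep|\le e_\ep(v_\ep).
\]
So the functions $\phi_i\circ v_\ep$ are precompact in $L^1$. Also $\int W(v_\ep)\to0$, and $W$ grows quadratically. Hence a subsequence of $v_\ep$ converges in $L^1$ to some $p_\Omega$. Each $\Omega_i$ has finite perimeter by the coarea formula. Any limit of the energy measures dominates $|D(\phi_i\circ p_\Omega)|$, which equals $\sigma_{ij}\calH^{n-1}$ on $I_{ij}$. The sets $I_{ij}$, $i<j$, are essentially disjoint, and (i) follows.

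(ii) Fix $\eta>0$. Take an almost shortest path from $p_i$ to $p_j$ and parametrize it with speed $\sqrt{2W+\eta'}$, where $\eta'$ is small. This gives a Lipschitz map $\gamma_{ij}:\R\to\R^m$ that equals $p_i$ on $(-\infty,-\tau]$ and $p_j$ on $[\tau,\infty)$, and satisfies
\[
\int\Big(\tfrac12|\gamma_{ij}'|^2+W(\gamma_{ij})\Big)\le\sigma_{ij}+\eta .
\]
If $\tau'$ is large enough, the $\tau\ep$-neighborhoods of the different sheets are disjoint outside the $\tau'\ep$-neighborhood of $\Gamma\cup T$. In these neighborhoods take $\gamma_{ij}(s_{ij}/\ep)$, where $s_{ij}$ is the signed distance to $\Sigma_{ij}$, and elsewhere take $p_S$.

Multiply the result by a cut-off function with gradient $O(1/\ep)$ that vanishes within distance $\tau'\ep$ of $\Gamma\cup T$ and equals $1$ beyond distance $2\tau'\ep$. The region affected has volume $O(\ep^2)$ and energy $O(\ep)$. The sheets contribute at most $L+C\eta+o(1)$. A diagonal argument as $\eta\to0$ completes the proof. \qed

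\end{document}
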